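# Piecewise linear Nash embeddings in optimal dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every flat $n$-torus is isometric to an embedded polyhedral hypersurface of $\mathbb R^{n+1}$. More generally, the piecewise linear Nash–Kuiper theorem holds for closed flat manifolds in every dimension and every positive codimension. We also prove that every short map from a compact $n$-dimensional Euclidean polyhedron to $\mathbb R^{2n+1}$ is a uniform limit of piecewise linear isometric embeddings. This lowers Minemyer's dimension $3n$ to the optimal value.

## 1. Introduction

A *polyhedron* is a finite simplicial complex whose simplices carry Euclidean metrics that agree on common faces. A map from a polyhedron to $\mathbb R^N$ is *short* if it is 1-Lipschitz on each simplex. It is *PL isometric* if it preserves distances on each simplex of some finite subdivision. Such a map may fold, and the difficulty is to make it injective.

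### Previous results

Burago and Zalgaller [BZ] proved the PL analogue of the Nash–Kuiper theorem for surfaces in $\mathbb R^3$. Lazarus and Tallerie [LT] made that construction effective for flat 2-tori, and found one triangulation that realizes all of them. Doyle, Lander, Schwartz and Trettel [DLST] have since found such a triangulation with eight vertices.

Much less is known in dimension $n\ge3$. Saucan [S] argued that the Burago–Zalgaller proof does not extend directly. Every $n$-polyhedron has a PL isometric map to $\mathbb R^n$ (Zalgaller [Z] in low dimensions, Krat [Kr] in general), and these maps approximate all short maps (Akopyan [A]). They are generally not injective.

The best general embedding theorem I know is Minemyer's [M]: short maps to $\mathbb R^N$ can be approximated by PL isometric embeddings if $N\ge3n$. He calls $2n+1$ the "ultimate goal", and reaches it only with maps that are not required to be PL.

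For flat $n$-tori, appending $n$ folded coordinates to a short embedding gives dimension $2n+1$. Products of known examples give $\lceil 3n/2\rceil$ for tori that split orthogonally into factors of dimension at most two. I know of no earlier example in codimension one with $n\ge3$.

### New results

**Theorem A.** Let $M$ be a closed flat $n$-manifold, let $N>n$, and let $f:M\to\mathbb R^N$ be a $C^1$ isometric immersion. For every $\varepsilon>0$ there is a locally injective PL isometric map $F:M\to\mathbb R^N$ such that
$$|F-f|<\varepsilon\quad\text{and}\quad\|dF-df\|<\varepsilon$$
on each of its $n$-simplices. If $f$ is an embedding, $F$ can be chosen to be an embedding.

**Corollary.** Every strictly short smooth embedding of a closed flat $n$-manifold in $\mathbb R^N$, $N>n$, is a uniform limit of PL isometric embeddings. In particular, every flat $n$-torus has a PL isometric embedding in $\mathbb R^{n+1}$.

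*Proof.* Apply the Nash–Kuiper theorem and then Theorem A. The torus $T^n$ embeds smoothly in $\mathbb R^{n+1}$: inductively, take the boundary of a tube about $T^{n-1}\subset\mathbb R^n\subset\mathbb R^{n+1}$. Scaling makes this embedding strictly short. ∎

**Theorem B.** Let $P$ be a polyhedron of dimension $n\ge1$, and let $N\ge2n+1$. Every short map $P\to\mathbb R^N$ is a uniform limit of PL isometric embeddings.

Both dimensions are optimal. No closed $n$-manifold embeds in $\mathbb R^n$. By the van Kampen–Flores theorem, the $n$-skeleton of the $(2n+2)$-simplex does not embed in $\mathbb R^{2n}$.

I treat only compact spaces, whereas [M] allows locally finite complexes. I do not settle the codimension-one problem for manifolds with cone singularities.

### Method

Theorem A uses the scheme that [LT], following [BZ], applies to flat tori. One starts from a conformal contraction, passes to a scale where it is almost linear, and fits together exact local foldings whose shapes are controlled independently of that scale.

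We replace the explicit folding of a triangle by Brehm's extension theorem, which by itself gives no control on self-intersections. We regain control by performing the folding in Lorentz-boosted coordinates and in random frames. Compactness makes the estimates uniform, and the Lovász local lemma makes them hold everywhere at once.

Describing short maps by an indefinite form is classical (Minty), and the boost is a relative of Pogorelov's transformation of isometric pairs. Boissonnat, Dyer and Ghosh used the local lemma in a similar way to avoid degenerate Delaunay simplices.

Theorem B uses the Voronoi cones of Zalgaller and Krat; see [PY] for surfaces. The new step is to give the cells distinct weights, so that a single axis separates all the cones.

## 2. Quoted results

- **Brehm [B].** If $n\le N$, every 1-Lipschitz map from a finite subset of $\mathbb R^n$ to $\mathbb R^N$ extends to a map on $\mathbb R^n$ that is PL isometric on every cube.
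- **Nash–Kuiper [N, Ku].** If $N>n$, every strictly short smooth embedding of a closed Riemannian $n$-manifold in $\mathbb R^N$ is a uniform limit of $C^1$ isometric embeddings.
- **Minemyer [M].** Every polyhedron has a PL isometric embedding in some $\mathbb R^D$. We use no bound on $D$.
- **Local lemma [EL].** Suppose each of finitely many events has probability at most $1/(4k)$, and is independent of the family of all but at most $k$ of the others. Then with positive probability none occurs.

We also use basic facts about semialgebraic sets [D]: quantifier elimination, dimension counting, and the existence of semialgebraic sections of projections.

Equip $E=\mathbb R^n\times\mathbb R^N$ with the form
$$q(x,y)=|x|^2-|y|^2.$$
Call a subset of $E$ *short* if $q(z-z')\ge0$ for all its points $z,z'$. Equivalently, it is the graph of a 1-Lipschitz map on a subset of $\mathbb R^n$. Call a simplex or a plane *null* if $q(z-z')=0$ for all its points. Equivalently, it is the graph of a distance-preserving map. Points count as null simplices.

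**Lemma 1.** Let $n\le N$. If the vertices of finitely many null simplices form a short set, then the simplices lie in the graph of a map $\mathbb R^n\to\mathbb R^N$ that is PL isometric on every cube. In particular, their union is short.

*Proof.* Apply Brehm's theorem to the vertices. A 1-Lipschitz map that preserves the distance between two points is affine on the segment joining them. By induction on faces, the graph of the extension contains each simplex. ∎

## 3. Proof of Theorem A

### 3.1. Choices depending only on $n$ and $N$

Write $y=(y',y'')\in\mathbb R^n\times\mathbb R^{N-n}$, and put $\|(x,y)\|=|x|+|y|$. Set
$$C=[-4,4]^n,\quad \rho=4\sqrt n,\quad R=5\rho,$$
$$J=\lceil(2R+1)^n\rceil,\quad L=2JR,\quad k_0=\lceil(2L+1)^n\rceil.$$

Let $G$ be the Lie group of affine maps of $E$ whose linear parts preserve $q$, and let $\mu$ be a left Haar measure on $G$. The group preserves shortness and nullity. Call $\tau\in G$ *standard with shift $t$* if
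$$\tau(x,y',y'')=(Ox+t,\;Oy',\;O''y''),$$
where $O,O''$ are orthogonal and $|t|\le L$. The standard elements form a compact set $G_0$.

Fix a compact neighbourhood $U$ of the identity in $G$ so small that
$$\|\alpha^{-1}\tau\beta\gamma z-\tau z\|\le1
\qquad(\alpha,\beta,\gamma\in U,\ \tau\in G_0,\ \|z\|\le2\rho).\tag{1}$$
In particular $\|\gamma z-z\|\le1$ for such $\gamma$ and $z$. Put $\Omega=G_0UU$, a compact set.

A *patch* is a finite list of null $n$-simplices whose projections to $\mathbb R^n$ have union $C$, and whose vertices together with $0$ form a short set. We use the same symbol for the union of these simplices. By Lemma 1, this union is the graph of a PL isometric map $u:C\to\mathbb R^N$ with $u(0)=0$. Hence $|x|,|y|\le\rho$ on a patch.

We fix a Borel *extension rule*. Its input is a finite list $D$ of points of $E$. If $D\cup\{0\}$ is short, it outputs a patch $S$ such that $S\cup D$ is short. Otherwise it outputs a fixed patch.

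Such a rule exists. Lemma 1 shows that a suitable patch is always available. For a given input length and a given number $m$ of output simplices, the admissible input–output pairs form a semialgebraic set. Choose a semialgebraic section for each length and each $m$, and use the least $m$ available for the given input.

Finally, a null linear $n$-plane $\Pi$ is the graph of a linear isometry $A=(A',A''):\mathbb R^n\to\mathbb R^N$. Put
$$\kappa(\Pi)=\min_{|\xi|=1}|\xi+A'\xi|.$$
The group $G$ acts on these planes through linear parts.

**Lemma 2.** For each $\Pi$, we have $\kappa(\gamma\Pi)>0$ for $\mu$-almost every $\gamma\in G$.

*Proof.* Apply the linear part of $\gamma$, and then the map $(x,y)\mapsto x+y'$, to a fixed basis of $\Pi$. The determinant of the resulting vectors is analytic in $\gamma$, and it vanishes exactly when $\kappa(\gamma\Pi)=0$.

Since $N>n$, the connected group $SO(N)\subset G$, acting on $y$, is transitive on null linear $n$-planes. So every component of $G$ contains an element taking $\Pi$ to the graph of $\xi\mapsto(\xi,0)$, for which $\kappa=2$. Thus the determinant is not identically zero on any component, and its zero set has measure zero. ∎

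### 3.2. Boosted charts

Fix $\lambda\in(0,1)$ and put $s=\sqrt{1-\lambda^2}$. Let $h>0$ be small in terms of $M$, $f$ and $\lambda$. Define a linear automorphism of $E$ by
$$B(x,y',y'')=h\,(x+\lambda y',\;\lambda x+y',\;sy'').$$
Then $q\circ B=h^2s^2q$, so $B$ and $B^{-1}$ preserve shortness and nullity.

Choose a maximal $h$-separated set of *sites* in $M$. Every point of $M$ is within $h$ of a site. Call two distinct sites *adjacent* if their distance is at most $Rh$. By volume comparison, each site has at most $J-1$ neighbours, and at most $k_0$ sites lie within $Lh$ of it. Order the sites, and colour them with $1,\dots,J$ so that adjacent sites have different colours.

For each site $a$, choose an isometric chart $e_a$ from a ball of fixed small radius in $\mathbb R^n$ into $M$, with $e_a(0)=a$. Choose an isometry $m_a$ of $\mathbb R^N$ with $m_a(0)=\lambda f(a)$, whose linear part restricts to $d(f\circ e_a)_0$ on $\mathbb R^n\times0$.

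If $d(a,b)\le Lh$, then $e_a^{-1}e_b$ extends to an isometry $x\mapsto Ox+ht_{ab}$ of $\mathbb R^n$, where $|t_{ab}|=d(a,b)/h$. Put
$$T_{ab}=B^{-1}\,(e_a^{-1}e_b\times m_a^{-1}m_b)\,B\in G.$$
We have $T_{ab}T_{bc}=T_{ac}$ whenever all three are defined.

Since $df$ is uniformly continuous, the linear part of $m_a^{-1}m_b$ is $O\oplus O''+o(1)$ for some orthogonal $O''$. Its translation part is $(\lambda ht_{ab},0)+o(h)$. These estimates are uniform in $a,b$ as $h\to0$.

Without the error terms, $T_{ab}$ would be exactly a standard element $\tau_{ab}$ with shift $t_{ab}$. As $h^{-1}B$ is a fixed linear map, the errors contribute $o(1)$ to $T_{ab}$. So for small $h$,
$$T_{ab}\in\tau_{ab}U.\tag{2}$$

### 3.3. Compatible patches

Choose an element $\gamma_a\in U$ for each site, for now arbitrarily. Put $g_{ab}=\gamma_a^{-1}T_{ab}\gamma_b$. Then $g_{ab}g_{bc}=g_{ac}$, and (1) and (2) give
$$\|g_{ab}z-\tau_{ab}z\|\le1\qquad(\|z\|\le2\rho).\tag{3}$$

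Start with $S_a=\{0\}$ for every site. In round $j=1,\dots,J$, update each site $a$ of colour $j$ as follows. List the vertices of the sets $g_{ab}S_b$, with $b$ running in order through the neighbours of $a$. Replace $S_a$ by the output of the extension rule on this list.

**Lemma 3.** At every stage, $S_a\cup g_{ab}S_b$ is short whenever $d(a,b)\le2Rh$.

*Proof.* The case $a=b$ is clear. Suppose $d(a,b)>Rh$, and let $z\in S_a$ and $z'\in S_b$. The $x$-part of $\tau_{ab}z'-z$ has length at least $R-2\rho=3\rho$, and its $y$-part has length at most $2\rho$. By (3), the claim holds whatever the patches are.

For adjacent sites we use induction on the rounds. Initially the claim follows from $|t_{ab}|\ge1$ and $\|g_{ab}0-(t_{ab},0)\|\le1$.

Suppose $a$ is about to be updated. Any two of its neighbours are within $2Rh$ of each other. By the induction hypothesis and the identity $g_{ab}g_{bc}=g_{ac}$, the set
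$$\{0\}\cup\bigcup_{b\text{ adjacent to }a}g_{ab}S_b$$
is short. By the extension rule and Lemma 1, it remains short when the new patch $S_a$ is added. No neighbour of $a$ changes in this round. ∎

### 3.4. Choosing the frames

**Lemma 4.** There is $\eta>0$, depending only on $n$ and $N$, with the following property. The $\gamma_a$ can be chosen so that, for every site $a$, the direction plane of each $n$-simplex of $\gamma_aS_a$ has $\kappa\ge\eta$.

*Proof.* Choose the $\gamma_a$ independently, each with law $\mu|_U/\mu(U)$.

Fix a site $a$, and let $\mathcal N_a$ be the ball of radius $J$ about $a$ in the adjacency graph. It has $k\le k_0$ sites, pairwise within distance $Lh$. Its *type* is its isomorphism class as an ordered, coloured graph with root $a$. The types belong to a finite set depending only on $n$.

For $b\in\mathcal N_a$ put $H_b=T_{ab}\gamma_b$. Then $H_a=\gamma_a$ and $g_{bc}=H_b^{-1}H_c$. By induction, the patch at a site of colour $j$ depends only on the data within graph distance $j$ of that site. So $S_a$ can be computed by running the procedure on $\mathcal N_a$ alone.

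With $g_{bc}$ defined as $H_b^{-1}H_c$, this procedure makes sense for every $H\in G^k$. It yields a patch $S(H)$ at the root. The function $H\mapsto S(H)$ is Borel, is determined by the type, and is unchanged when all the $H_b$ are multiplied on the left by the same element.

Let $\kappa^*(H)$ be the minimum of $\kappa(H_a\Pi)$ over the direction planes $\Pi$ of the $n$-simplices of $S(H)$. We claim that $\kappa^*>0$ almost everywhere on $G^k$.

Use the variables $H_a$ and $H_a^{-1}H_b$ for $b\ne a$. By left invariance, this change of variables preserves $\mu^k$. Fixing the variables $H_a^{-1}H_b$ fixes $S(H)$, and hence fixes its finitely many planes. The claim follows from Lemma 2 and Fubini's theorem.

By (2) and left invariance, our random $H$ takes values in $\Omega^k$ and has density at most $\mu(U)^{-k}$. Therefore
$$\Pr(\kappa^*<\eta)\le\mu(U)^{-k}\,\mu^k\{H\in\Omega^k:\kappa^*(H)<\eta\}.$$
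The right side depends only on $\eta$ and the type. It tends to $0$ with $\eta$, because $\Omega^k$ has finite measure. Choose $\eta$ so that it is at most $1/(4k_0)$ for every type.

The bad event $\kappa^*<\eta$ at $a$ depends only on the $\gamma_b$ with $b\in\mathcal N_a$. The set $\mathcal N_a$ meets at most $k_0$ sets $\mathcal N_{a'}$. By the local lemma, some choice avoids all the bad events. ∎

The essential point is that $\eta$ depends on neither $\lambda$ nor $h$.

### 3.5. Assembling the map

Fix frames as in Lemma 4, and put
$$\Sigma_a=(e_a\times m_a)B\gamma_aS_a\subset M\times\mathbb R^N.$$
We show that $\Sigma=\bigcup_a\Sigma_a$ is the graph of the required map.

**There is at most one point of $\Sigma$ over each point of $M$.** The projection of $\Sigma_a$ lies within $(2\rho+1)h$ of $a$. If the projections of $\Sigma_a$ and $\Sigma_b$ meet, then $d(a,b)\le(4\rho+2)h\le Rh$. In the chart $e_a\times m_a$, the set $\Sigma_a\cup\Sigma_b$ is then
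$$B\gamma_a(S_a\cup g_{ab}S_b).$$
This set is short by Lemma 3, so it is a graph.

**There is at least one.** Let $S_a$ be the graph of $u$. Given $x\in C$, take a site $b$ within $h$ of $e_a(hx)$. Then $d(a,b)\le Rh$ and $|x-t_{ab}|\le1$. The points $(x,u(x))$ and $g_{ab}0$ form a short set, so (3) gives $|u(x)|\le2$.

Let $\varphi(x)$ be the first component of $h^{-1}B\gamma_a(x,u(x))$. By (1), $|\varphi(x)-x|\le3$. For $|v|\le1$, the continuous map $x\mapsto v+x-\varphi(x)$ sends $C$ into itself. Brouwer's theorem gives a solution of $\varphi(x)=v$. Hence the projection of $\Sigma_a$ contains the ball of radius $h$ about $a$. These balls cover $M$.

So $\Sigma$ is the graph of a map $F:M\to\mathbb R^N$. As $\Sigma$ is a finite union of null simplices, $F$ is PL isometric on a common subdivision of their projections.

**Estimates.** On the projection of $\Sigma_a$ we have $|F-\lambda f(a)|=O(h)$. Thus
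$$|F-f|\le(1-\lambda)\max|f|+O(h).\tag{4}$$

Consider an $n$-simplex of $\gamma_aS_a$, whose direction plane is the graph of $A$. For a unit vector $\xi$, the map $h^{-1}B$ sends $(\xi,A\xi)$ to $(v,w)$, where
$$v=\xi+\lambda A'\xi,\qquad w=(\lambda\xi+A'\xi,\;sA''\xi).$$
By Lemma 4, $|v|\ge\eta-(1-\lambda)$. Also
$$w-(v,0)=\big((1-\lambda)(A'\xi-\xi),\;sA''\xi\big).$$
In the charts $e_a$ and $m_a$, we have $dF(v)=w$ and $df_a(v)=(v,0)$. If $1-\lambda<\eta$, it follows that
$$\|dF-df\|\le\frac{2(1-\lambda)+\sqrt{1-\lambda^2}}{\eta-(1-\lambda)}+o(1)\qquad(h\to0).\tag{5}$$
Choose first $\lambda$ close to $1$, and then $h$ small. The right sides of (4) and (5) become less than $\varepsilon$.

**Injectivity.** There is $r>0$, depending only on $M$ and $f$, such that $\|df-df_p\|\le1/4$ in a flat chart on the $r$-ball about any point $p$. We may assume $\varepsilon\le1/4$. Integration along a segment then gives
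$$|F(p)-F(p')|\ge d(p,p')/2\qquad\text{for }d(p,p')\le r.$$
So $F$ is locally injective. If $f$ is an embedding, then $|f(p)-f(p')|$ has a positive lower bound for $d(p,p')\ge r$. Hence $F$ is injective when $\varepsilon$ is small. This proves Theorem A. ∎

## 4. Embedding polyhedra in $\mathbb R^{2n+1}$

From here on, the notation is independent of Section 3. All distances are Euclidean.

### 4.1. Voronoi centres adapted to subspaces

We treat two settings together. Either $X=\mathbb R^D$ and a *flat* is an affine subspace, or $X=S^{D-1}$ and a *flat* is a nonzero linear subspace of $\mathbb R^D$.

**Lemma 5.** Let $\mathcal L$ be a finite family of flats of codimension at least two, and let $Q\subset X$ be compact. There is a finite set $Z\subset X$, with at least two points, that has the following property.

$(*)$ For all $L\in\mathcal L$ and $x\in L\cap Q$, every point of the set nearest to $x$ lies in $L$.

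*Proof.* Add to $\mathcal L$ all intersections of its members that meet $X$. List the flats as $L_1,\dots,L_m$ in order of nondecreasing dimension, and put $d_i=\operatorname{dist}(\cdot,L_i)$. We choose radii $r_1\ge\dots\ge r_m>0$ in turn, and define closed sets
$$S_0=X,\qquad S_i=S_{i-1}\setminus\{0<d_i<r_i\}.$$
Any given point of $S_{i-1}$ belongs to $S_i$ once $r_i$ is small enough. In particular, we can keep two fixed points in every $S_i$. We also require:

- $(a_i)$ If $p\in S_{i-1}$, $0<d_i(p)\le r_i$ and $d_l(p)\le r_i$, then $L_i\subset L_l$.
- $(b_i)$ The set $S_i$ has property $(*)$.

Condition $(b_0)$ is trivial. We show that $(a_i)$ and $(b_i)$ hold for all small $r_i$.

*Condition $(a_i)$.* Suppose $L_i\not\subset L_l$. If $L_i\cap L_l$ misses $X$, then $d_i+d_l$ has a positive lower bound on $X$, so no such $p$ exists for small $r_i$. Otherwise $L_i\cap L_l=L_j$ for some $j<i$, and $d_j\le\mathrm{const}\cdot(d_i+d_l)$. For small $r_i$ this gives $d_j(p)<r_j$. Hence $p\in L_j\subset L_i$, contradicting $d_i(p)>0$.

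*Condition $(b_i)$.* Suppose it fails along a sequence of radii tending to $0$. After passing to a subsequence, we have a flat $L$, points $x_k\in L\cap Q$, and points $z_k\notin L$ nearest to $x_k$ in the corresponding set $S_i$, with $x_k\to x$ and $z_k\to z$. Then $z$ is nearest to $x$ in $S_{i-1}$, so $z\in L$ by $(b_{i-1})$.

The point $z$ lies on no $L_j$ with $j<i$. Otherwise $L_j\cap L$ would be a flat of index less than $i$ through $z$. It would contain all points of $S_{i-1}$ near $z$, including $z_k$ for large $k$. Writing $K=L_i$, we deduce that $z\in K$ implies $K\subset L$.

Call $L_j$ *active* if $j<i$ and $d_j(z)=r_j$. Near $z$, the set $S_{i-1}$ is defined by the inequalities $d_j\ge r_j$ for the active flats. By the conditions $(a_j)$, the active flats are nested, and they are contained in every member of $\mathcal L$ through $z$.

Let $A\subset L$ be a flat with orthogonal projection $\pi$. For $w\in L\setminus A$ and $p\in X$, define
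$$p^{A,w}=\pi p+\operatorname{dist}(p,A)\,\frac{w-\pi w}{|w-\pi w|}.$$
This is $p$ rotated about $A$ towards $w$. It lies in $X\cap L$, and has the same distance as $p$ from every subflat of $A$. Unless it equals $p$, it is strictly nearer to $w$ than $p$ is.

Suppose first that $z\in K$ and that $x_k\notin K$ for infinitely many $k$. The points $z_k^{K,x_k}$ tend to $z$, and have the same distances as $z_k$ from $K$ and from the active flats. So they eventually lie in $S_i$. This contradicts the choice of $z_k$.

Otherwise, either $z\notin K$, or $z\in K$ and $x_k\in K$ for all large $k$. In the latter case replace $L$ by $K$. In both cases, all points of $L\cap S_{i-1}$ in a fixed neighbourhood of $z$ lie in $S_i$ for large $k$.

If no flat is active, then $z$ is interior to $S_{i-1}$ in $X$, so $z=x$. Then $x_k\in S_i$ for large $k$, which forces $z_k=x_k\in L$, a contradiction.

If some flat is active, let $A$ be the largest one. Since $z\notin A$, condition $(b_{i-1})$ gives $x\notin A$. Small rotations about $A$ keep $z$ in $S_{i-1}$. So $z$ locally minimizes the distance to $x$ on its orbit, which is a sphere of positive dimension. This forces $z=z^{A,x}$. The points $z_k^{A,x_k}$ therefore tend to $z$. They eventually lie in $L\cap S_{i-1}$, and hence in $S_i$. This again contradicts the choice of $z_k$, and proves $(b_i)$.

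*Passing to a finite set.* For each $L\in\mathcal L$, both $S_m\cap L$ and $S_m\setminus L$ are closed. By $(b_m)$ and compactness,
$$\operatorname{dist}(x,S_m\setminus L)-\operatorname{dist}(x,S_m\cap L)$$
has a positive lower bound on $L\cap Q$. Let $Z$ consist of the two fixed points and of sufficiently fine finite nets in sufficiently large bounded parts of the sets $S_m\cap L$. ∎

Since $Z$ is finite and $Q$ is compact, property $(*)$ persists when the functions $|x-z|^2$ are perturbed slightly and uniformly on $Q$.

### 4.2. Cones

A *cone complex* is a finite complex of simplicial cones with a common apex, carrying Euclidean inner products that agree on common faces.

**Proposition 6.** Every cone complex of dimension at most $d$ has an injective, positively homogeneous map to $\mathbb R^{2d}$ that is a linear isometry on each cone of a finite subdivision.

*Proof.* We use induction on $d$. The case $d=0$ is trivial.

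Apply Minemyer's theorem to a polyhedral neighbourhood of the apex, sending the apex to $0$. The embedding is homogeneous near the apex, and this germ extends homogeneously to an embedding of the whole complex. So it suffices to embed a finite union $W$ of nonzero linear subspaces $L\subset\mathbb R^D$ of dimension at most $d$. We may assume $D\ge d+2$.

Take $Z$ from Lemma 5 with $Q=X=S^{D-1}$. Choose distinct small angles $\theta_z>0$ for $z\in Z$, and put
$$\ell_z(x)=\frac{\langle x,z\rangle}{\cos\theta_z},\qquad \ell=\max_z\ell_z,\qquad V_z=\{\ell=\ell_z\}.$$
For small angles the following hold.

1. $\ell_z(z)>\ell_{z'}(z)$ whenever $z'\ne z$.
2. If $L\cap V_z\ne\{0\}$, then $z\in L$.
3. The form $|x|^2-\ell_z(x)^2$ is positive definite on each hyperplane $\{\ell_z=\ell_{z'}\}$, $z'\ne z$.

For the third statement, note that when all angles are zero the form is nonnegative with kernel $\mathbb Rz$, and the hyperplane does not contain $z$.

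Let $Y=W\cap\bigcup_z\partial V_z$. By statements 1 and 2, $\dim Y\le d-1$. Subdivide $Y$ into simplicial cones, compatibly with the subspaces $L$ and the faces of the $V_z$. By statement 3, the form $|y|^2-\ell(y)^2$ makes $Y$ a cone complex. The induction hypothesis gives an injective, homogeneous PL map $j:Y\to\mathbb R^{2d-2}$ with
$$|j(y)|^2=|y|^2-\ell(y)^2.$$

Each $x\in W\setminus Y$ lies in exactly one $V_z$. By statement 1, it can be written uniquely as $y+\alpha z$ with $y\in\partial V_z$ and $\alpha>0$. By statement 2, $y\in Y$. Taking $\alpha=0$ on $Y$ itself, define
$$F(y+\alpha z)=\big(j(y),\;\ell(y)+\alpha\cos\theta_z,\;\alpha\sin\theta_z\big)\in\mathbb R^{2d}.$$
This map is linear on each cone spanned by a point $z\in L$ and a cone of $L\cap\partial V_z$ on which $j$ is linear. These cones cover $W$. Moreover,
$$|F(y+\alpha z)|^2=|y|^2+2\alpha\langle y,z\rangle+\alpha^2=|y+\alpha z|^2,$$
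so $F$ is isometric on each of them.

The first component of $F$ determines $y$. The last two then determine $\alpha$. If $\alpha>0$, they also determine $\theta_z$, and hence $z$. So $F$ is injective. ∎

### 4.3. Polyhedra

**Proposition 7.** Every $n$-dimensional polyhedron $P$ has a PL isometric embedding in $\mathbb R^{2n+1}$.

*Proof.* By Minemyer's theorem, after subdivision we may regard $P$ as a complex in $\mathbb R^D$ with $D\ge n+2$. Apply Lemma 5 to the affine hulls $L$ of its simplices, with $Q=P$, to get a set $Z_0$. Form $Z$ by adding the vertices of a large simplex that contains $Z_0$ in its interior. Take these vertices so far away that none is nearest to a point of $P$.

Choose distinct small numbers $t_z>0$, and put
$$w(x)=\min_{z\in Z}\big(|x-z|^2-t_z^2\big).$$
Let $V_z$ be the set where $z$ attains the minimum. For $z\in Z_0$, this is a bounded convex polytope. If the weights are small, it contains $z$ in its interior, and its facet hyperplanes are at distance greater than $t_z$ from $z$.

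By $(*)$, the polyhedron $P$ is contained in the union of the sets $L\cap V_z$ with $z\in Z_0\cap L$. Each of these sets is the cone with apex $z$ over $L\cap\partial V_z$. Let $Y$ be the union of these bases. Then $\dim Y\le n-1$. Triangulate $Y$ so that each base is a subcomplex.

Form the abstract cone complex over $Y$, containing $Y$ as the section where the coefficients of the generators sum to $1$. On the cone over a simplex with vertices $y_a$, use the Gram matrix
$$\Gamma_{ab}=\tfrac12\big(w(y_a)+w(y_b)-|y_a-y_b|^2\big).$$
These matrices agree on common faces. If the simplex lies in $\partial V_z$, then $\Gamma_{ab}=\langle y_a-z,y_b-z\rangle-t_z^2$, and so
$$\sum_{a,b} c_ac_b\Gamma_{ab}=\Big|\sum_a c_a(y_a-z)\Big|^2-t_z^2\Big(\sum_a c_a\Big)^2.$$
If $c\ne0$ and $\sum c_a=0$, this is positive by affine independence. If $\sum c_a=1$, it is positive because $\sum c_ay_a$ lies on a facet hyperplane of $V_z$. Hence $\Gamma$ is positive definite.

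Proposition 6 gives an embedding $j$ of this cone complex in $\mathbb R^{2n}$. By the displayed formula, $j$ is PL isometric on $Y$ and satisfies $|j(y)|^2=w(y)$ there. On each set $L\cap V_z$ with $z\in Z_0\cap L$, define $F(z)=(0,t_z)$ and
$$F\big((1-\alpha)z+\alpha y\big)=\big(\alpha j(y),\;(1-\alpha)t_z\big)
\qquad(y\in L\cap\partial V_z,\ 0<\alpha\le1).$$
Different cells meet only where $\alpha=1$, so $F$ is well defined.

Consider the simplex spanned by $z$ and a simplex of the base on which $j$ is affine. The map $F$ is affine on it. It preserves all its edge lengths, because $j$ is isometric on the base and
$$|F(y)-F(z)|^2=w(y)+t_z^2=|y-z|^2.$$
So $F$ is PL isometric.

Since $j$ is injective on the whole cone complex, the vector $\alpha j(y)$ determines $\alpha$, and it determines $y$ if $\alpha>0$. If $\alpha<1$, the last coordinate determines $t_z$, and hence $z$. So $F$ is injective. Restrict it to $P$. ∎

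## 5. Proof of Theorem B

Let $f:P\to\mathbb R^N$ be short, with $N\ge2n+1$. By Proposition 7, after subdivision we may regard $P$ as a complex in $\mathbb R^N$. We fold a neighbourhood of $P$ so as to approximate $f$, and then put $P$ in general position inside that neighbourhood.

### Step 1. A contraction of a neighbourhood

Let $O\subset P$ be relatively open. Call $g:O\to\mathbb R^N$ *smoothable* if, for every compact $Q\subset O$ and every $\epsilon>0$, there is a smooth map $\varphi:\mathbb R^N\to\mathbb R^N$ with
$$|\varphi-g|<\epsilon\quad\text{and}\quad\|d\varphi\|<1+\epsilon\quad\text{on }Q.$$
This property passes to uniform limits. It is also local. Indeed, if local approximations $\varphi_i$ are combined using a fixed smooth partition of unity $\chi_i$, then on $Q$
$$d\Big(\sum_i\chi_i\varphi_i\Big)=\sum_i\chi_i\,d\varphi_i+\sum_i(\varphi_i-g)\otimes d\chi_i,$$
and the last sum can be made arbitrarily small.

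We claim that every continuous $g$ that is locally 1-Lipschitz on each simplex is smoothable. We prove this for sets $O$ missing the $(k-1)$-skeleton, by downward induction on $k$. For $k=n+1$, the set $O$ is empty.

By locality and induction, it suffices to work near a point $p$ in the relative interior of a $k$-simplex $\tau$. Take a small open ball about $p$ that meets only simplices containing $\tau$, and in which these simplices agree with their tangent cones at $p$. Use coordinates $(x,y)$ centred at $p$, along and normal to $\tau$. Put
$$\sigma_\delta(x,y)=\big(x,\;\max(0,1-\delta/|y|)\,y\big),\qquad \sigma_\delta(x,0)=(x,0).$$
This map is 1-Lipschitz and moves points by at most $\delta$. Within the ball, it sends each simplex into itself.

The map $g\circ\sigma_\delta$ is smoothable off $\tau$ by induction. Near $\tau$ it equals $g(x,0)$, a 1-Lipschitz function of $x$ alone, so it is smoothable there by convolution. Locality and the limit $\delta\to0$ prove the claim.

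Apply the claim to $f$, and multiply the approximation by a constant slightly less than $1$. We obtain a smooth map $\varphi$, as close to $f$ on $P$ as we wish, with $\|d\varphi\|\le c<1$ on the $3r$-neighbourhood of $P$ for some $r>0$.

### Step 2. Folding the neighbourhood

Take a grid of closed cubes of diameter $\delta\le(1-c)r/12$. The cubes that meet $P$ form a neighbourhood $\Omega$ of $P$. We construct a PL isometric map $\Phi:\Omega\to\mathbb R^N$ with $|\Phi-\varphi|\le\delta$. The existence of such approximations also follows from [A].

Set $\Phi=\varphi$ at the centres of these cubes. We extend over one cube at a time, maintaining
$$|\Phi(p)-\Phi(p')|\le|p-p'|\quad\text{whenever both are defined and }|p-p'|\le r.\tag{6}$$

To treat a new cube, take all centres within $r/3$ of its centre, together with those of their cubes that have already been treated. This set has diameter at most $r$. By (6) and Lemma 1, applied in equal dimensions, we can extend $\Phi$ from this set over the new cube.

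On every treated cube, comparison with the centre gives $|\Phi-\varphi|\le\delta$. The new pairs in (6) that are not covered by the extension have $|p-p'|\ge r/3-\delta\ge r/4$. For these pairs,
$$|\Phi(p)-\Phi(p')|\le c|p-p'|+2\delta\le|p-p'|.$$
So (6) is maintained.

### Step 3. General position

Let $I$ be the isometry group of $\mathbb R^N$. On each of finitely many simplices covering $\Omega$, the map $\Phi$ agrees with an element of $I$. So there is a finite set $\mathcal T\subset I$ such that $\Phi(p)=\Phi(p')$ implies $p'=Tp$ for some $T\in\mathcal T$.

Call $\gamma\in I$ *bad* if $\gamma x'=T\gamma x$ for some $T\in\mathcal T$ and some distinct $x,x'\in P$. Fix $T$ and put $p=\gamma x$. The triple $(x,x',p)\in P\times P\times\mathbb R^N$ then satisfies
$$0<|x-x'|=|p-Tp|.$$
The polynomial $|x-x'|^2$ is nonconstant on every product of two $n$-simplices. So for fixed $p$, the admissible pairs $(x,x')$ form a set of dimension at most $2n-1$. The triples therefore form a semialgebraic set of dimension at most $2n-1+N$.

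For each triple, the isometries with $\gamma x=p$ and $\gamma x'=Tp$ form a coset of a copy of $O(N-1)$. This coset has dimension $\dim I-(2N-1)$. Thus the bad set has dimension at most
$$(2n-1+N)+\dim I-(2N-1)=\dim I+2n-N<\dim I.$$

Hence there are isometries $\gamma$ arbitrarily close to the identity that are not bad. For these, $\gamma P\subset\Omega$, and $F=\Phi\circ\gamma|_P$ is PL isometric and injective. Finally, on $P$,
$$|F-f|\le\delta+|\varphi\circ\gamma-\varphi|+|\varphi-f|,$$
and all three terms can be made arbitrarily small. This proves Theorem B. ∎
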